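\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\Sp{\mathbb S}
\def\M{\mathcal M}
\def\eps{\epsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[Bilinear maximal averages over spheres]{Restricted convolutions and sharp bounds for\\ bilinear maximal averages over spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
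For $d\ge2$ and $\frac1r=\frac1p+\frac1q$, we prove that the operator
$$\M(f,g)(x)=\sup_{t>0}\int_{\Sp^{d-1}}|f(x+t\omega)\,g(x-t\omega)|\,d\sigma(\omega)$$
maps $L^p(\R^d)\times L^q(\R^d)$ to $L^r(\R^d)$ when
$$\frac dp+\frac1q<d-1,\qquad \frac1p+\frac dq<d-1,\qquad \frac1p+\frac1q<1,$$
and that it is unbounded if any of these inequalities is strictly reversed. In the plane the antipodal map can be replaced by any nontrivial rotation, so we also obtain the range of boundedness, up to its boundary, of the maximal average over equilateral triangles in $\R^2$. The proofs rest on $L^2$ estimates for convolutions restricted to cones, to graphs and to affine subspaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The model for maximal estimates over curved surfaces is the theorem of Stein \cite{St76} ($d\ge3$) and Bourgain \cite{B86} ($d=2$): if $\sigma$ is normalized surface measure on $\Sp^{d-1}$ and $A_tf(x)=\int f(x+t\omega)\,d\sigma(\omega)$, then
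\begin{equation}\label{stein}
\Big\|\sup_{t>0}|A_tf|\Big\|_{L^p(\R^d)}\lesssim\|f\|_{L^p(\R^d)},\qquad p>\frac d{d-1}.
\end{equation}
We find the corresponding range for a product of two functions, evaluated either at antipodal points of a sphere or at two vertices of a rotating plane triangle. We identify $\R^2$ with $\C$.

\begin{definition}
A pair $(d,\zeta)$ is \emph{admissible} if $d\ge3$ and $\zeta=-1$, or if $d=2$ and $\zeta\in\C\setminus\{0\}$ satisfies $\Re\zeta\ne1$ and $\Re(1/\zeta)\ne1$. For such a pair, let
$$T_t(f,g)(x)=\int_{\Sp^{d-1}}f(x+t\omega)\,g(x+t\zeta\omega)\,d\sigma(\omega),\qquad \M_\zeta(f,g)=\sup_{t>0}T_t(|f|,|g|).$$
\end{definition}

In the plane, admissibility means that the points $0,1,\zeta$ are distinct and that the triangle they form has no right angle at $1$ or at $\zeta$. Every $\zeta\neq1$ of modulus one is allowed, and $\zeta=e^{i\pi/3}$ gives equilateral triangles. Note that $\M_\zeta(f,g)=\M_{1/\zeta}(g,f)$.

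By scaling, a bound $\M_\zeta:L^p\times L^q\to L^r$ requires $\frac1r=\frac1p+\frac1q$. H\"older's inequality and (\ref{stein}) give such a bound when $r>\frac d{d-1}$, while Stein's example shows that $p,q>\frac d{d-1}$ is necessary. The true range lies strictly between these two.

\begin{theorem}\label{main}
Let $(d,\zeta)$ be admissible, $1\le p,q\le\infty$ and $\frac1r=\frac1p+\frac1q$. If
\begin{equation}\label{range}
\frac dp+\frac1q<d-1,\qquad \frac1p+\frac dq<d-1,\qquad \frac1p+\frac1q<1,
\end{equation}
then
\begin{equation}\label{mainest}
\|\M_\zeta(f,g)\|_{L^r(\R^d)}\lesssim\|f\|_{L^p(\R^d)}\|g\|_{L^q(\R^d)}.
\end{equation}
If one of the inequalities in (\ref{range}) holds with $>$ in place of $<$, then (\ref{mainest}) fails.
\end{theorem}

\begin{corollary}\label{diagonal}
The operator $\M_\zeta$ maps $L^p\times L^p$ to $L^{p/2}$ for $p>3$ when $d=2$, and for $p>2$ when $d\ge3$. Neither threshold can be lowered.
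\end{corollary}

\begin{remark}\label{vertices}
In the $(\frac1p,\frac1q)$ plane, (\ref{range}) describes a polygon. Its vertices are $(0,0)$, $(\frac{d-1}d,0)$ and $(0,\frac{d-1}d)$, together with $(\frac13,\frac13)$ if $d=2$, and with $(\frac{d-2}{d-1},\frac1{d-1})$ and $(\frac1{d-1},\frac{d-2}{d-1})$ if $d\ge3$. We do not decide the cases of equality in (\ref{range}). For finite $p,q$ satisfying (\ref{range}), the usual density argument gives $T_t(f,g)\to fg$ almost everywhere as $t\to0$.
\end{remark}

Our approach is related to the work of Geba, Greenleaf, Iosevich, Palsson and Sawyer \cite{GGIPS}. They derive multilinear bounds from $L^2$ estimates for a convolution restricted to a set of lower dimension. Such estimates need no positivity, so they can be applied to Littlewood-Paley pieces. In \cite{GGIPS} the convolution is $(f\otimes g)*K$, the set is the diagonal of $\R^{2d}$, and a maximal theorem follows if the dyadic pieces of $\widehat K$ decay in $L^2$ on the planes orthogonal to the diagonal. For our kernels these norms grow like $2^{j/2}$. Our estimates concern other restrictions.

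In the plane, freezing $f$ at a point $y$ confines $(x,t)$ to the cone $t=|x-y|$, and we restrict the circular averages of $g$ to that cone. For $\chi\in C^\infty(\Sp^{d-1})$, put
$$A^\chi_tf(x)=\int f(x+t\omega)\chi(\omega)\,d\sigma(\omega),\qquad B^\chi_tg(x)=\int g(x+t\zeta\omega)\chi(\omega)\,d\sigma(\omega).$$

\begin{theorem}\label{cone}
Let $d=2$, $\zeta\ne0$ and $\Re\zeta\ne1$. There is $c_1>0$ with the following property. Let $\omega_0\in\Sp^1$, let $\chi$ be supported in $\{|\omega-\omega_0|\le c_1\}$, and let $\Gamma$ be a compact subset of the sector $\{x\ne0:\ |\frac x{|x|}+\omega_0|\le2c_1\}$. Then, for smooth $g$ and uniformly for $|s-1|\le c_1$,
$$\int_\Gamma\big|B^\chi_{s|x|}g(x)\big|^2\,dx\lesssim\|g\|_{H^{-1/2}(\R^2)}^2.$$
\end{theorem}

From now on all sets and functions are Borel. We fix a function $t:\R^d\to(0,\infty)$, and an operator written without the subscript $t$ is evaluated at $t=t(x)$. For instance, $T(f,g)(x)=T_{t(x)}(f,g)(x)$. All bounds are uniform in this function.

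Let $\phi\ge0$ be smooth, with integral one and support in a small ball about $0$, and let $\phi_\delta=\delta^{-d}\phi(\cdot/\delta)$. Write $S_jf=f*\phi_{2^{-j}}$ for $j\ge0$, $S_{-1}=0$, and $\Delta_j=S_j-S_{j-1}$. Integrating Thm. \ref{cone} over the vertex of the cone gives a bilinear inequality with no loss in $j$.

\begin{corollary}\label{weighted}
Let $\zeta$ and $\chi\ge0$ be as in Thm. \ref{cone}, and let $t(\cdot)$ take values in a compact interval $I\subset(0,\infty)$. If the support of $\phi$ is small enough, depending on $\zeta$ and $I$, then for $f\ge0$ and all $j\ge0$,
$$\int_{\R^2}A^\chi S_jf(x)\,\big|B^\chi\Delta_jg(x)\big|^2\,dx\lesssim\|f\|_1\|g\|_2^2.$$
\end{corollary}

When $\zeta=-1$ there is a second restricted convolution. Lift $f$ and $g$ to measures on the paraboloid in $\R^{d+1}$. By the parallelogram law, their convolution at the point $(2x,2|x|^2+2t^2)$ is a constant times $t^{d-2}T_t(f,g)(x)$. So $T(f,g)$ is essentially the restriction of this convolution to an arbitrary graph.

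\begin{theorem}\label{graph}
Let $d=3$, $\zeta=-1$ and $1\le t(\cdot)\le2$. For $E,F\subset B(0,R)$ and $0<\eps<1$,
$$\|T(1_E,1_F)\|_{L^2(\R^3)}^2\le C_{\eps,R}\,(|E||F|)^{1-\eps}.$$
\end{theorem}

For $d\ge4$ we restrict once more, to affine subspaces of dimension three. These three restrictions lead to the following single-scale estimate, from which we deduce Thm. \ref{main}.

\begin{theorem}\label{local}
Let $(d,\zeta)$ be admissible, $1\le t(\cdot)\le2$, $0<\alpha\le\frac12$ and $0<\eps<1$. Let $E,F,X\subset B(0,R)$, and suppose that $T(1_E,1_F)>\alpha$ on $X$. Then
\begin{equation}\label{localest}
\alpha^\kappa|X|^n\le C_{\eps,R}\,\alpha^{-\eps}|E|^{n-\eps}|F|^{1-\eps},\qquad
(\kappa,n)=\begin{cases}(3,1),&d=2,\\(d-1,d-2),&d\ge3.\end{cases}
\end{equation}
\end{theorem}

Sec. \ref{maximal} reviews earlier work, gives the counterexamples and derives Thm. \ref{main} from Thm. \ref{local}. The planar results are proved in Sec. \ref{plane}, and Thm. \ref{graph} in Sec. \ref{three}. Sec. \ref{higher} completes the proof of Thm. \ref{local}, and Sec. \ref{remarks} lists the questions that remain.

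\section{Maximal estimates for bilinear averages}\label{maximal}

Bilinear analogues of (\ref{stein}) were introduced in \cite{GGIPS}. The main example there is the average of $f\otimes g$ over $\Sp^{2d-1}$, whose full range was found by Jeong and Lee \cite{JL20}. Palsson and Sovine \cite{PS20} introduced the maximal average over equilateral triangles in dimensions $d\ge3$, and Cook, Lyall and Magyar \cite{CLM21} went beyond H\"older's inequality for nondegenerate triangles when $d\ge4$. See Iosevich, Palsson and Pham \cite{IPP26} for recent work on asymmetric estimates for the triangle operator. In \cite{JL20} and \cite{CLM21}, the point where $g$ is evaluated still ranges over a sphere after the point where $f$ is evaluated has been fixed. For $T_t$, either point determines the other.

In the plane, Greenleaf and Iosevich \cite{GI12} introduced $T_t$ to study the triangles determined by fractal sets. Greenleaf, Iosevich, Krause and Liu \cite{GIKL} proved sharp bounds in the Banach range for fixed $t$. The planar maximal operator $\M_{-1}$ was taken up by Bhojak, Choudhary, Shrivastava and Shuin \cite{BCSS}, who gave necessary conditions and treated a linearized version. It is the spherical counterpart of Lacey's bilinear maximal function \cite{L00}. We know of no earlier bound for $\M_\zeta$ with $r\le\frac d{d-1}$.

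\subsection{Necessary conditions}

Let $\delta>0$ be small.

\begin{example}\label{plates}
Take a maximal $\delta$-separated set $\{x_\nu\}$ in $\{1\le|x|\le2\}$, and put
$$\omega_\nu=-\frac{x_\nu}{|x_\nu|},\qquad e_\nu=\frac{\zeta\omega_\nu}{|\zeta|},\qquad z_\nu=x_\nu+|x_\nu|\zeta\omega_\nu.$$
Let $E=B(0,C\delta)$, and let $F$ be the union of the $O(\delta^{-d})$ plates
$$\{z:\ |z-z_\nu|\le C\delta,\ |(z-z_\nu)\cdot e_\nu|\le C\delta^2\}.$$
Then $|E|\lesssim\delta^d$ and $|F|\lesssim\delta$. If $|x-x_\nu|\le\delta$, choose $t=|x_\nu|-|\zeta|^{-1}(x-x_\nu)\cdot e_\nu$. For $|\omega-\omega_\nu|\le\delta$, both $x+t\omega$ and $x+t\zeta\omega-z_\nu$ are $O(\delta)$, and
$$(x+t\zeta\omega-z_\nu)\cdot e_\nu=t|\zeta|\,(\omega-\omega_\nu)\cdot\omega_\nu=O(\delta^2).$$
Hence $\M_\zeta(1_E,1_F)\gtrsim\delta^{d-1}$ on the whole annulus, and (\ref{mainest}) forces $\frac dp+\frac1q\le d-1$. Replacing $\zeta$ by $1/\zeta$ gives $\frac1p+\frac dq\le d-1$.
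\end{example}

\begin{example}\label{chords}
Let $\zeta=-1$ and $E=F=\{y:\ ||y|^2-1|\le\delta\}$. For $|x|\le\frac12$, choose $t^2=1-|x|^2$. Then $|x\pm t\omega|^2=1\pm2t\,x\cdot\omega$, so $\M_{-1}(1_E,1_F)(x)\gtrsim\delta$. Thus (\ref{mainest}) forces $\frac1p+\frac1q\le1$. The parallelogram law plays the same part in Bourgain's example for three-term progressions \cite{B86b}.
\end{example}

When $d=2$, the third condition follows from the first two. So these examples prove the negative part of Thm. \ref{main}.

\subsection{Linear estimates}

Let $P_j$, $j\ge0$, be the standard inhomogeneous Littlewood-Paley projections. We use two known facts: there are $N=N(d)$ and $0<c<1$ such that
\begin{align}
\Big\|\sup_{1\le t\le2}|A^\chi_tP_jf|\Big\|_2&\lesssim\|\chi\|_{C^N}\,2^{-j(d-2)/2}\|f\|_2,\label{L2}\\
\Big\|\sup_{1\le t\le2}|A^\chi_tP_jf|\Big\|_4&\lesssim\|\chi\|_{C^N}\,2^{-cj}\|f\|_4.\label{L4}
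\end{align}
The first follows from stationary phase and Plancherel's theorem \cite[Ch. XI]{St93}. For $d\ge3$ the second follows by interpolation with $L^\infty$, and for $d=2$ it is the estimate behind the circular maximal theorem \cite{B86,MSS92}.

For $\delta$ a power of $2$, let $\E_\delta$ denote averaging over the dyadic cubes of side $\delta$. If $b=f-\E_\delta f$ or $b=f-f*\phi_\delta$, then $\|P_jb\|_4\lesssim\min(1,2^j\delta)\|f\|_4$. Summing (\ref{L4}) in $j$, we get for $\delta\le1$ and $1\le t(\cdot)\le2$
\begin{equation}\label{decay}
\|A^\chi b\|_4\lesssim\|\chi\|_{C^N}\,\delta^c\|f\|_4.
\end{equation}
The same holds for $B^\chi$, after a rotation and a dilation. Also, by (\ref{stein}), $A1_E=0$ a.e. if $|E|=0$, so null sets can be ignored throughout.

The next lemma is a Calder\'on-Zygmund argument of a standard kind; cf. Christ \cite{C88}.

\begin{lemma}\label{scales}
Let $0<\alpha\le\frac12$ and $|E|<\infty$.

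(a) There is $C_0$ such that, if $1\le t(\cdot)\le2$ and $|E|\le\alpha^{C_0}$, then $|\{A1_E>\alpha\}|\lesssim|E|$.

(b) For arbitrary $t(\cdot)$, there are a set $\Omega$ and sets $E_k\subset E$, $k\in\mathbb Z$, with
$$|\Omega|\lesssim\alpha^{-1}|E|,\qquad\sum_k|E_k|\lesssim\log(1/\alpha)\,|E|,$$
such that $A1_{E\setminus E_k}(x)\le\alpha$ whenever $x\notin\Omega$ and $2^k\le t(x)<2^{k+1}$.
\end{lemma}

\begin{proof}
(a) We have $A(1_E*\phi_\delta)\lesssim\delta^{-1}|E|$, and this is at most $\alpha/2$ if $\delta=C|E|/\alpha$. By (\ref{decay}), the set in question has measure $\lesssim\alpha^{-4}\delta^{4c}|E|$, which is $\lesssim|E|$ if $C_0$ is large.

(b) Consider the maximal dyadic cubes $Q$ with $|E\cap Q|>2^{-d-1}\alpha|Q|$. They cover almost all of $E$, their total measure is $\lesssim\alpha^{-1}|E|$, and $E$ has density at most $\alpha/2$ in each. Let $E^l$ be the part of $E$ in the cubes of side $2^l$, and let $b_l=1_{E^l}-\E_{2^l}1_{E^l}$. Let $J$ be the least integer with $2^{-cJ}\le\alpha$, and set
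$$E_k=\bigcup_{k-J\le l<k}E^l.$$
Then $\sum_k|E_k|\le J|E|$.

Define $k=k(x)$ by $2^k\le t(x)<2^{k+1}$. If $x\notin\bigcup5Q$, the sphere with center $x$ and radius $t(x)$ misses $E^l$ for all $l\ge k$. Since $\sum_l\E_{2^l}1_{E^l}\le\alpha/2$, for almost every such $x$
$$A1_{E\setminus E_k}(x)\le\frac\alpha2+H(x),\qquad H(x)=\sum_{s>J}|Ab_{k(x)-s}(x)|.$$
Applying a rescaled form of (\ref{decay}) on each set $\{k(x)=k\}$ gives
$$\|H\|_4\lesssim\sum_{s>J}2^{-cs}\Big(\sum_k|E^{k-s}|\Big)^{1/4}\lesssim\alpha|E|^{1/4}.$$
Take $\Omega$ to be the union of the cubes $5Q$, the set $\{H>\alpha/2\}$ and a null set.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We assume Thm. \ref{local}. If $p$ or $q$ is infinite, (\ref{mainest}) follows from (\ref{stein}). Otherwise we may majorize $|f|$ and $|g|$ by lower semicontinuous functions, for which the supremum can be taken over rational $t$. So it is enough to bound $T$ uniformly in $t(\cdot)$.

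We claim that, for sets of finite positive measure with $|E|\le|F|$, and for $0<\alpha\le\frac12$,
\begin{equation}\label{global}
|\{T(1_E,1_F)>2\alpha\}|\lesssim_\eps\alpha^{-\frac\kappa{n+1}-\eps}\,|E|^{\frac n{n+1}}|F|^{\frac1{n+1}}.
\end{equation}
Take $\Omega$ and $E_k$ from Lemma \ref{scales}(b), and put
$$\beta=\alpha^{\frac\kappa{n+1}}\big(|F|/|E|\big)^{\frac n{n+1}}\ge\alpha^{3/2}.$$
Let $\Omega'$ be the set where the Hardy-Littlewood maximal function of $1_F$ exceeds $\beta$, so that $|\Omega'|\lesssim|F|/\beta$.

For a dyadic cube $Q$ of side $2^k$, let $X_Q$ be the set of $x\in Q\setminus(\Omega\cup\Omega')$ with $2^k\le t(x)<2^{k+1}$ and $T(1_E,1_F)(x)>2\alpha$. Let $Q^*$ be a large fixed dilate of $Q$. Then
$$T(1_{E_k\cap Q^*},1_{F\cap Q^*})>\alpha\quad\text{on }X_Q,$$
and $|F\cap Q^*|\lesssim\beta|Q|$ unless $X_Q$ is empty. Rescale $Q$ to a unit cube. We apply Lemma \ref{scales}(a) if $|E_k\cap Q^*|\le\alpha^{C_0}|Q|$, and Thm. \ref{local} otherwise. In either case,
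$$|X_Q|\lesssim\big(1+\alpha^{-C\eps}(\beta\alpha^{-\kappa})^{1/n}\big)\,|E_k\cap Q^*|.$$
Summing over $Q$ and $k$, the left side of (\ref{global}) is at most a constant times
$$\frac{|E|}\alpha+\frac{|F|}\beta+\log(1/\alpha)\big(1+\alpha^{-C\eps}(\beta\alpha^{-\kappa})^{1/n}\big)|E|.$$
By the choice of $\beta$,
$$\frac{|F|}\beta=(\beta\alpha^{-\kappa})^{1/n}|E|=\alpha^{-\frac\kappa{n+1}}|E|^{\frac n{n+1}}|F|^{\frac1{n+1}}\ge\frac{|E|}\alpha.$$
This proves (\ref{global}).

If $|F|\le|E|$, we apply (\ref{global}) with $1/\zeta$ in place of $\zeta$ and the two sets interchanged. Since $n\ge1$, the resulting bound is at least as strong as (\ref{global}). So (\ref{global}) and its mirror image hold for all $E$ and $F$. Together with (\ref{stein}), this gives
$$|\{T(1_E,1_F)>\alpha\}|\lesssim\alpha^{-r}|E|^a|F|^{1-a}$$
for $a\in\{\frac n{n+1},\frac1{n+1}\}$, $r>\frac\kappa{n+1}$, and also for $a\in\{0,1\}$, $r>\frac d{d-1}$.

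This is the restricted weak type inequality at $(\frac1p,\frac1q)=(\frac ar,\frac{1-a}r)$, and such points approach every vertex listed in Remark \ref{vertices}. Taking geometric means, $T$ is of restricted weak type throughout the interior of the polygon. The multilinear Marcinkiewicz theorem \cite{GK01} says that restricted weak type at three noncollinear points $(\frac1p,\frac1q)$, with $\frac1r=\frac1p+\frac1q$, implies strong type inside the triangle they span. This gives (\ref{mainest}). \qed

\section{Restriction to cones: proofs in the plane}\label{plane}

\subsection{Proof of Thm. \ref{cone}}

For $x\in\Gamma$, write $\omega_x=-x/|x|$ and $\omega=\omega_xe^{i\theta}$. Then $x+s|x|\zeta\omega=x(1-s\zeta e^{i\theta})$, and $|\theta|\le4c_1$ on the support of $\chi$. Let $\psi$ be a smooth cutoff equal to $1$ on $[-4c_1,4c_1]$ and supported in $[-5c_1,5c_1]$. Expanding $\chi$ in its Fourier series,
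$$B^\chi_{s|x|}g(x)=\frac1{2\pi}\sum_{m\in\mathbb Z}\widehat\chi(m)\,\omega_x^m\int g\big(x(1-s\zeta e^{i\theta})\big)e^{im\theta}\psi(\theta)\,d\theta.$$
Choose branches of the logarithm on the sector and near $1-\zeta$, and put
$$v=\log x,\qquad\Phi(\theta)=\log(1-s\zeta e^{i\theta}),\qquad G(v)=\Psi(v)g(e^v).$$
Here $\Psi\in C_0^\infty(\R^2)$ equals $1$ at all the points $v+\Phi(\theta)$ that occur, and the exponential is injective near its support. The $m$th integral becomes the convolution
$$\int G(v+\Phi(\theta))\,e^{im\theta}\psi(\theta)\,d\theta.$$

With $z=s\zeta e^{i\theta}$, one computes
$$\Phi'=\frac{-iz}{1-z},\qquad\Im\frac{\Phi''}{\Phi'}=\Re\frac1{1-z}=\frac{1-\Re z}{|1-z|^2}.$$
If $c_1$ is small, both are bounded away from zero, so the curve $\Phi$ has nonvanishing curvature. By van der Corput's lemma, the multiplier of the convolution is $O\big((1+|m|)(1+|\xi|)^{-1/2}\big)$. Plancherel's theorem and the rapid decay of $\widehat\chi(m)$ now bound the $L^2(\Gamma)$ norm by $C\|G\|_{H^{-1/2}}$. Finally, $\|G\|_{H^{-1/2}}\lesssim\|g\|_{H^{-1/2}}$, because Sobolev spaces are locally invariant under diffeomorphisms. \qed

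\subsection{Proof of Cor. \ref{weighted}}

We have $A^\chi_tS_jf(x)=\int k(x-y,t)f(y)\,dy$, where
$$0\le k(x,t)=\int\phi_{2^{-j}}(x+t\omega)\chi(\omega)\,d\sigma(\omega)\lesssim2^j.$$
Put $\delta=c_12^{-j}$. If the support of $\phi$ is small, $t\in I$ and $k(x,t)\ne0$, then $x$ lies in a fixed set $\Gamma$ as in Thm. \ref{cone}, and $t=s|x|$ with $|s-1|\le\delta$. By Fubini's theorem and translation invariance, it suffices to prove that
\begin{equation}\label{thick}
\int_\Gamma\sup_{|s-1|\le\delta}|h(x,s)|^2\,dx\lesssim2^{-j}\|g\|_2^2,\qquad h(x,s)=B^\chi_{s|x|}\Delta_jg(x).
\end{equation}
The supremum is at most a constant times
$$\delta^{-1}\int_{|s-1|\le\delta}|h|^2\,ds+\delta\int_{|s-1|\le\delta}|\partial_sh|^2\,ds.$$
Moreover, $\partial_sh$ is $|x|$ times a sum of two operators of the same type, applied to the components of $\nabla\Delta_jg$. So Thm. \ref{cone} bounds the left side of (\ref{thick}) by a constant times
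$$\|\Delta_jg\|_{H^{-1/2}}^2+\delta^2\|\nabla\Delta_jg\|_{H^{-1/2}}^2\lesssim2^{-j}\|g\|_2^2.$$
The last step is clear for $j=0$. For $j\ge1$ it holds because the multiplier of $\Delta_j$ is $O\big(\min(2^{-j}|\xi|,\,2^j|\xi|^{-1})\big)$. \qed

\subsection{Proof of Thm. \ref{local} for $d=2$}

Take a finite smooth partition of unity on $\Sp^1$, by functions $\chi\ge0$ supported in short arcs. Then
$$T(1_E,1_F)\le\sum_\chi\min(A^\chi1_E,\,B^\chi1_F).$$
After dividing $\alpha$ by a constant and splitting $X$, we may assume that $A^\chi1_E>\alpha$ and $B^\chi1_F>\alpha$ on $X$, for a single $\chi$. Put $a_j=A^\chi S_j1_E$ and $b_j=B^\chi S_j1_F$. Cor. \ref{weighted} applies to $\zeta$. It also applies to $1/\zeta$ with the radius $|\zeta|t(\cdot)$, which interchanges $A^\chi$ and $B^\chi$. Hence
\begin{equation}\label{both}
\int\Big(a_j|b_j-b_{j-1}|^2+b_j|a_j-a_{j-1}|^2\Big)\,dx\lesssim|E||F|,\qquad j\ge0.
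\end{equation}

Let $J$ be the least positive integer with $2^{-4cJ}\le\alpha|E||F|$, and let $X'$ be the part of $X$ where $a_J,b_J\ge3\alpha/4$. By (\ref{decay}),
$$|X\setminus X'|\lesssim\alpha^{-4}2^{-4cJ}\le\alpha^{-3}|E||F|.$$
Fix $x\in X'$. Since $a_{-1}=b_{-1}=0$, there is a largest $j\in[0,J]$ such that
$$\max\big(|a_j-a_{j-1}|,\ |b_j-b_{j-1}|\big)\ge\frac\alpha{4(J+1)}.$$
The later increments of each sequence add up to at most $\alpha/4$, so $a_j,b_j\ge\alpha/2$. For this $j$, the integrand in (\ref{both}) is therefore $\gtrsim\alpha^3J^{-2}$ at $x$. Summing (\ref{both}) over $0\le j\le J$ gives $\alpha^3|X'|\lesssim J^3|E||F|$. As $J^3\lesssim_\eps(\alpha|E||F|)^{-\eps}$, this proves (\ref{localest}). \qed

\section{Restriction to graphs: three dimensions}\label{three}

In this section $d=3$ and $\zeta=-1$. Let
$$\mathcal Ef(\xi,s)=\int_{\R^3}f(y)\,e^{-iy\cdot\xi+is|y|^2}\,dy.$$
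We need the mixed-norm form of Tao's bilinear restriction theorem \cite{T03}, due to Lee and Vargas \cite{LV08}; see also Candy \cite{Ca19}. In $\R^d$ it gives an $L^a_sL^b_\xi$ bound for $1<a,b\le2$ with $\frac1a+\frac{d+1}{2b}<\frac{d+1}2$. We use only the following case.

\begin{theorem}[\cite{LV08,Ca19}]\label{LV}
Let $1<a\le2$. If $f,g\in L^2(\R^3)$ are supported in subsets of $B(0,R)$ that have sufficiently small diameter and are at distance at least $1$ from each other, then
$$\Big(\int_\R\|\mathcal Ef(\cdot,s)\,\mathcal Eg(\cdot,s)\|_{L^2(\R^3)}^a\,ds\Big)^{1/a}\le C_{a,R}\|f\|_2\|g\|_2.$$
\end{theorem}

Bilinear restriction estimates for the cone were applied to the linear circular maximal function by Lee \cite{Le03}. Here the paraboloid lies over the physical variable, and the separation of the supports is automatic because antipodal points are far apart.

\subsection{Thickened spheres}

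For $f,g\ge0$ and $0<\gamma\le\frac14$, let
$$\M^\gamma(f,g)(x)=\sup_{1\le t\le2}\ \frac1\gamma\int_{||u|-t|\le\gamma}f(x+u)g(x-u)\,du.$$

\begin{lemma}\label{shell}
If $f$ and $g$ are supported in $B(0,R)$, then $\|\M^\gamma(f,g)\|_2\le C_{\eps,R}\,\gamma^{-\eps}\|f\|_2\|g\|_2$ for every $\eps>0$.
\end{lemma}

\begin{proof}
Split $f$ and $g$ into boundedly many pieces with small supports. Since $2|u|\ge\frac32$ in the integral, only pairs of pieces at distance at least $1$ contribute. Consider one such pair.

Choose a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-10,10]$ and $\widehat\psi$ compactly supported. Majorize the indicator of the shell by $\psi\big(2(|u|^2-t^2)/\gamma\big)$. Fourier inversion gives
$$\M^\gamma(f,g)(x)\lesssim\int_{|s|\le C/\gamma}\Big|\int f(x+u)g(x-u)e^{2is|u|^2}\,du\Big|\,ds.$$
Now $2|u|^2=|x+u|^2+|x-u|^2-2|x|^2$. So the inner integral has the same modulus as $(f_s*g_s)(2x)$, where $f_s=e^{is|\cdot|^2}f$ and $g_s=e^{is|\cdot|^2}g$. By Minkowski's inequality and Plancherel's theorem,
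$$\|\M^\gamma(f,g)\|_2\lesssim\int_{|s|\le C/\gamma}\|\mathcal Ef(\cdot,s)\,\mathcal Eg(\cdot,s)\|_2\,ds.$$
Apply H\"older's inequality in $s$, and then Thm. \ref{LV} with $a$ close to $1$.
\end{proof}

\subsection{Proof of Thm. \ref{graph}}

We cannot let $\gamma\to0$ in Lemma \ref{shell}. Instead, we use the pigeonhole principle to find a scale, polynomial in $|E||F|$, at which the sphere can be thickened at small cost.

Let $\eta$ be the largest power of $2$ not exceeding $\min(|E||F|,\frac14)$, so that $\eta\approx|E||F|$. Fix an integer $i_0\ge2/\eps$ and a large integer $M$, and put $\gamma_i=\eta^{M^{i-1}}$ for $1\le i\le i_0+1$. Let $Q_0\supset B(0,R)$ be a fixed finite union of unit dyadic cubes. Define
$$m_i=\max\big(\eta1_{Q_0},\ \E_{\gamma_1}1_E,\ \dots,\ \E_{\gamma_i}1_E\big),$$
and define $m_i'$ in the same way from $F$. These functions are constant on dyadic cubes of side $\gamma_i$, and
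$$\int m_i\lesssim_\eps|E|,\qquad\int m_i'\lesssim_\eps|F|.$$

On $Q_0$ the sequence $m_i$ increases and stays in $[\eta,1]$. So at each point of $Q_0$, the inequality $m_{i+1}\le\eta^{-\eps}m_i$ fails for fewer than $1/\eps$ indices $i$. Let $E_i$ be the part of $E$ where it holds, and define $F_i$ likewise. Every pair in $E\times F$ lies in some $E_i\times F_i$ with $i\le i_0$, and hence
$$T(1_E,1_F)\le\sum_{i=1}^{i_0}T(1_{E_i},1_{F_i}).$$
Fix $i$, and write $\gamma=\gamma_i$ and $\delta=\gamma_{i+1}=\gamma^M$. The set $E_i$ is the intersection of $E$ with a union of dyadic cubes of side $\delta$, and similarly for $F_i$. Therefore
\begin{equation}\label{flat}
\E_\delta1_{E_i}\le\eta^{-\eps}m_i,\qquad\E_\delta1_{F_i}\le\eta^{-\eps}m_i'.
\end{equation}

Take a maximal $\gamma$-separated set $\{\omega_\nu\}\subset\Sp^2$, and a partition of unity $\chi_\nu\ge0$ with $\chi_\nu$ supported in $\{|\omega-\omega_\nu|\le2\gamma\}$ and $\|\chi_\nu\|_{C^N}\lesssim\gamma^{-N}$. Put
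$$h_\nu=|A^{\chi_\nu}(1_{E_i}-\E_\delta1_{E_i})|+|B^{\chi_\nu}(1_{F_i}-\E_\delta1_{F_i})|.$$
Apply the Cauchy-Schwarz inequality on each cap, and then (\ref{flat}). Since averages of functions bounded by $1$ are bounded by $1$, we obtain
\begin{align}
T(1_{E_i},1_{F_i})&\le\sum_\nu(A^{\chi_\nu}1_{E_i})^{1/2}(B^{\chi_\nu}1_{F_i})^{1/2}\nonumber\\
&\le\eta^{-\eps}\sum_\nu(A^{\chi_\nu}m_i)^{1/2}(B^{\chi_\nu}m_i')^{1/2}+C\sum_\nu h_\nu^{1/2}.\label{split}
\end{align}
The left side vanishes outside $B(0,R)$. By (\ref{decay}), the $L^2(B(0,R))$ norm of the last sum is $\lesssim\gamma^{-2}(\gamma^{-N}\delta^c)^{1/2}$. This is at most $\gamma\le\eta$ once $M$ is large in terms of $N$ and $c$.

For the other sum, let $f(y)$ and $g(y)$ be the suprema of $m_i^{1/2}$ and $(m_i')^{1/2}$ over $B(y,10\gamma)$. Then $\|f\|_2^2\lesssim_\eps|E|$ and $\|g\|_2^2\lesssim_\eps|F|$. For every $u\in B(t(x)\omega_\nu,\gamma)$,
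$$\big(A^{\chi_\nu}m_i(x)\big)^{1/2}\big(B^{\chi_\nu}m_i'(x)\big)^{1/2}\lesssim\gamma^2f(x+u)\,g(x-u).$$
These balls have bounded overlap and lie in the shell $||u|-t(x)|\le\gamma$. Averaging over each of them, we see that the first sum in (\ref{split}) is $\lesssim\M^\gamma(f,g)(x)$. We apply Lemma \ref{shell} with $\eps M^{-i_0}$ in place of $\eps$, so that its loss is at most $\eta^{-\eps}$. Altogether,
$$\|T(1_{E_i},1_{F_i})\|_2\lesssim_\eps\eta^{-2\eps}(|E||F|)^{1/2}+\eta\lesssim\eta^{\frac12-2\eps}.$$
Summing over $i$ and renaming $\eps$ proves the theorem. \qed

\medskip

By Chebyshev's inequality, Thm. \ref{graph} gives the case $d=3$ of Thm. \ref{local}.

\section{Restriction to subspaces: higher dimensions}\label{higher}

Now let $d\ge4$ and $\zeta=-1$. For a three-dimensional subspace $V\subset\R^d$, define $T^V$ in the same way as $T$, with $\sigma$ replaced by normalized measure on $\Sp^{d-1}\cap V$. If $dV$ is the invariant probability measure on the Grassmannian, then
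\begin{equation}\label{rotations}
T(f,g)=\int T^V(f,g)\,dV.
\end{equation}

\begin{lemma}\label{slices}
If $1\le t(\cdot)\le2$ and $E,F\subset B(0,R)$, then
$$\iint|T^V(1_E,1_F)(x)|^2\,dx\,dV\le C_{\eps,R}\,(|E||F|)^{1-\eps}.$$
\end{lemma}

\begin{proof}
As in Lemma \ref{shell}, we may assume that $E$ and $F$ are at distance at least $1$. For $u\in V^\perp$, let $\rho(V,u)$ be the product of the three-dimensional measures of $E\cap(u+V)$ and $F\cap(u+V)$. Apply Thm. \ref{graph} on each $u+V$, and then H\"older's inequality. The left side is at most a constant times
$$\iint_{|u|\le R}\rho^{1-\eps}\,du\,dV\lesssim\Big(\iint\rho\,du\,dV\Big)^{1-\eps}.$$
By polar coordinates,
$$\iint\rho\,du\,dV=\int_E\int\int_V1_F(y+v)\,dv\,dV\,dy=C_d\int_E\int_F|y-z|^{3-d}\,dz\,dy\lesssim|E||F|.\qedhere$$
\end{proof}

On its own, this lemma gives only the symmetric bound $\alpha^2|X|\lesssim(|E||F|)^{1-\eps}$. The asymmetric gain comes from a linear fact. If the spheres carry $\lambda$ times their expected share of $E$, then most of that mass lies in a set which few of their great $2$-spheres meet.

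\begin{lemma}\label{cover}
Let $1\le t(\cdot)\le2$, $0<\alpha\le\frac12$ and $E,X\subset B(0,R)$, and suppose that $\lambda:=\alpha|X|/|E|\ge1$. Then there is a set $U$ such that
\begin{equation}\label{coverest}
\int_XA1_{E\setminus U}\,dx\le\frac{\alpha|X|}2,\qquad\int_X\pi(x)\,dx\lesssim\big(\log\tfrac1\alpha\big)^{d-1}\lambda^{3-d}|X|,
\end{equation}
where $\pi(x)$ is the measure of the set of $V$ for which $x+t(x)(\Sp^{d-1}\cap V)$ meets $U$.
\end{lemma}

\begin{proof}
Define a measure $\mu$ by $\int h\,d\mu=\int_XAh\,dx$, and put $D_j=P_j\mu$. By (\ref{L2}) and duality,
\begin{equation}\label{Dj}
\|D_j\|_2\lesssim2^{-j(d-2)/2}|X|^{1/2}.
\end{equation}
In particular, $\mu$ has the density $\sum_jD_j\in L^2$. Also $\|D_j\|_\infty\lesssim2^j$, since the same bound holds for $P_j$ applied to the measure on each sphere.

Let $J$ be the least integer with $2^{-J}\le\alpha/C_1$, where $C_1$ is large, and put $L=\lambda/(4(J+1))$. Call a dyadic cube $Q$ of side $2^{-j}$, $0\le j\le J$, \emph{heavy} if $\sup_{3Q}|D_j|>L$. This requires $2^j\gtrsim L$. Let $\mathcal Q_j$ consist of the heavy cubes of side $2^{-j}$ that lie in no larger heavy cube, and let $U$ be the union of all the heavy cubes.

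Outside $U$ we have $\sum_{j\le J}|D_j|\le\lambda/4$. Using (\ref{Dj}) and $|E|\le|X|$, we get
$$\mu(E\setminus U)\le\frac\lambda4|E|+C2^{-J}|E|^{1/2}|X|^{1/2}\le\frac{\alpha|X|}2,$$
which is the first estimate in (\ref{coverest}).

Since $D_j$ has frequencies $O(2^j)$, the Plancherel-P\'olya inequality gives
$$W_j:=\sum_{Q\in\mathcal Q_j}|Q|\le L^{-2}\sum_{Q\in\mathcal Q_j}|Q|\sup_{3Q}|D_j|^2\lesssim L^{-2}\|D_j\|_2^2\lesssim L^{-2}2^{-j(d-2)}|X|.$$
If $Q\in\mathcal Q_j$, none of its ancestors is heavy, so $\sum_{i<j}|D_i|\le JL$ on $3Q$. The cubes $3Q$, $Q\in\mathcal Q_j$, have bounded overlap. Hence
\begin{equation}\label{mass}
\sum_{Q\in\mathcal Q_j}\mu(3Q)\lesssim JLW_j+W_j^{1/2}\Big\|\sum_{i\ge j}D_i\Big\|_2\lesssim JL^{-1}2^{-j(d-2)}|X|.
\end{equation}

Suppose that the sphere with center $x$ and radius $t(x)$ meets a cube $Q$ of side $2^{-j}$. Then $A1_{3Q}(x)\gtrsim2^{-j(d-1)}$. On the other hand, a random $V$ passes within $O(2^{-j})$ of a given unit vector with probability $O(2^{-j(d-3)})$. It follows that
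$$\pi(x)\lesssim\sum_j\sum_{Q\in\mathcal Q_j}2^{2j}A1_{3Q}(x).$$
Integrate over $X$ and use (\ref{mass}). Since $d\ge4$,
$$\int_X\pi\,dx\lesssim JL^{-1}|X|\sum_{\substack{0\le j\le J\\ 2^j\gtrsim L}}2^{-j(d-4)}\lesssim J^2L^{3-d}|X|\lesssim J^{d-1}\lambda^{3-d}|X|.\qedhere$$
\end{proof}

\noindent{\bf Proof of Theorem \ref{local} for $d\ge4$.}
Let $\lambda=\alpha|X|/|E|$. If $\lambda\ge1$, take $U$ from Lemma \ref{cover}. If $\lambda<1$, take $U=\R^d$, for which (\ref{coverest}) is trivial. Since $T(1_{E\setminus U},1_F)\le A1_{E\setminus U}$, the first part of (\ref{coverest}) and (\ref{rotations}) give
$$\frac{\alpha|X|}2\le\int_X\int T^V(1_{E\cap U},1_F)(x)\,dV\,dx.$$
For each $x$, the integrand vanishes outside a set of $V$ of measure $\pi(x)$. By the Cauchy-Schwarz inequality, Lemma \ref{slices} and the second part of (\ref{coverest}),
$$\alpha^2|X|^2\lesssim\big(\log\tfrac1\alpha\big)^{d-1}\lambda^{3-d}|X|\,(|E||F|)^{1-\eps}.$$
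Substituting the value of $\lambda$, we find
$$\alpha^{d-1}|X|^{d-2}\lesssim\big(\log\tfrac1\alpha\big)^{d-1}|E|^{d-2-\eps}|F|^{1-\eps}.$$
This gives (\ref{localest}), and completes the proofs of Thms. \ref{local} and \ref{main}. \qed

\section{Further remarks and open problems}\label{remarks}

Our single-scale estimates all lose a logarithm or a small power, which is why Thm. \ref{main} says nothing about the boundary of its range.

\begin{problem}
Determine which estimates hold when there is equality in (\ref{range}). The case $r=1$, $d\ge3$, is likely to need other tools. Indeed, $\M_{-1}$ dominates the corresponding maximal average over balls, so such a bound would contain a $d$-dimensional form of Lacey's theorem \cite{L00}.
\end{problem}

\begin{problem}
Does Thm. \ref{main} hold in the plane for triangles with a right angle at $1$ or at $\zeta$? Example \ref{plates} still applies. However, one of the two curves $\Phi$ that arise in Sec. \ref{plane} then has a point of zero curvature, so our proof of (\ref{both}) breaks down.
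\end{problem}

\end{document}
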